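\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The weak Leopoldt conjecture for triple products and for $\mathrm{GL}_2\times\mathrm{O}_m$}
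\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak Leopoldt conjecture for the tensor product of a two-dimensional and an orthogonal Galois representation of a totally real field, both regular and strongly irreducible, at any odd prime where they are potentially diagonalizable. The tensor product may have repeated Hodge--Tate weights, and nothing is assumed about residual representations. Examples are triple products of Hilbert modular forms whose weights are not all equal, and the odd-degree cohomology of $E_1\times E_2^n$ for non-CM elliptic curves $E_1,E_2$. No Euler system is used. A failure of the conjecture yields an oriented cycle of extensions, from which we construct an automorphic form on a definite unitary group that cannot exist.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d$ and $p$ an odd prime. Let $V$ be a $p$-adic representation of $G_F$, unramified outside a finite set $S$ containing the places above $p$ and $\infty$, and let $T\subset V$ be a stable lattice. Write $G_S=\Gal(F_S/F)$ for the Galois group of the maximal extension unramified outside $S$. The \emph{weak Leopoldt conjecture} for $V$ (see \cite{Jan} and \cite[Appendix~B]{PR}) asserts that
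\[
\rH^2\bigl(F_S/F(\mu_{p^\infty}),V/T\bigr)=0.
\]
Perrin-Riou's theory of arithmetic $p$-adic $L$-functions \cite{PR} rests on this statement. For an elliptic curve it says that the strict Selmer group over the cyclotomic tower is cotorsion. In that form, supplied over $\Q$ by Kato \cite{Kat}, it underlies Castella's leading term formula for signed Selmer groups \cite{Cas}. Castella points out that Perrin-Riou's formula is available for far more general $V$, but for most of those the conjecture is open.

The conjecture holds for Artin representations by Iwasawa's theorem. Beyond that case it has mostly been deduced from a non-zero Euler system, as in \cite{Kat,KLZ}, or on one branch from the vanishing of a Selmer group, as for adjoint representations \cite{NT}. For triple products no cyclotomic Euler system is known, even over $\Q$. We treat these and other tensor products by a different method.

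\subsection{Main result}

Representations have coefficients in a finite extension $L/\Q_p$, enlarged freely, with ring of integers $\cO$ and uniformizer $\varpi$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. A representation is \emph{strongly irreducible} if it is absolutely irreducible on every open subgroup. It is \emph{regular} if it is de Rham above $p$ with distinct Hodge--Tate weights at each embedding. Potential diagonalizability is defined in \cite[\S1.4]{BLGGT}. It is preserved by tensor operations, and it holds in the potentially crystalline ordinary case, in the Fontaine--Laffaille case \cite[Lem.~1.4.3]{BLGGT}, and in the two-dimensional potentially Barsotti--Tate case \cite[Lem.~4.4.1]{GK}.

\begin{thmintro}\label{thmA}
Let $U$ and $M$ be strongly irreducible regular representations of $G_S$, potentially diagonalizable at the places above $p$. Suppose that $\dim U=2$ and $\det U=\epsilon$, and that $M$ has dimension $m\geq3$ and preserves a non-degenerate symmetric bilinear form. Put $V=U\otimes M$. Then:
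\begin{itemize}
\item[(i)] $\rH^2(G_S,V(j))=0$ for every $j$ satisfying \eqref{eq:j} below, and so for all $j\gg0$.
\item[(ii)] The weak Leopoldt conjecture holds for $V$.
\end{itemize}
\end{thmintro}

Neither $U$ nor $M$ is assumed automorphic, and $V$ itself need not be regular.

\begin{corintro}\label{corB}
The weak Leopoldt conjecture holds for the following representations of $G_F$.
\begin{itemize}
\item[(i)] $V_f\otimes V_g\otimes V_h$, where $f,g,h$ are non-CM Hilbert newforms of trivial character and even parallel weights, not all equal, whose Galois representations are potentially diagonalizable above $p$. The last condition holds for all but finitely many $p$.
\item[(ii)] $\rH^i_{\text{\rm \'et}}\bigl((E_1\times E_2^n)_{\overline F},\Q_p\bigr)$ for all $n$ and all odd $i$, where $E_1,E_2$ are non-CM elliptic curves over $F$ with potentially good reduction above $p$, ordinary or supersingular.
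\end{itemize}
\end{corintro}

\begin{rem}
We prove nothing about the two hypotheses of \cite[Thm.~1(ii)]{Cas}, namely the finiteness of the Tate--Shafarevich group and the non-vanishing of the strict regulator. Nor do we reach a general triple product of three forms of equal weight, since the method requires $M$ to be regular.
\end{rem}

\subsection{Outline of the proof}

If $\rH^2(G_S,V(j))\neq0$, there is a non-zero locally trivial class in $\rH^1(G_S,V(-j))$. Together with a class in $\rH^1(G_S,V(j-1))$, it joins the three summands of
\[
X=U(j-1)\oplus M\oplus U(-j)
\]
by extensions in both directions. By Ribet's lemma, in the form of \cite[Ch.~1]{BC}, such a cycle appears when an irreducible family degenerates. We argue in the opposite direction. In Section~\ref{sec:cycle} the cycle is turned into a representation with values in a degeneration of a matrix algebra. In Section~\ref{sec:aut} such a representation is joined to an irreducible automorphic one, by a family that ramifies at auxiliary primes according to the rule
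\[
\rho(\text{inertia})=1+\eta\,\rho(\text{Frobenius}).
\]
The same rule deforms a space of automorphic forms, and this carries automorphy along the family. Section~\ref{sec:aux} supplies the automorphic end of the family, after tensoring $X$ with auxiliary representations. The outcome contradicts the Jacquet--Shalika bound.

Several ideas are borrowed. Patching at a point of characteristic zero with no residual hypothesis follows Pan \cite{Pan} and Newton--Thorne \cite{NT}, after Skinner--Wiles \cite{SW}, and the use of ultraproducts is due to Scholze. Trading residual irreducibility for a deep congruence over an extension field is, as far as we know, an idea of Thorne \cite{Tho}. Lifting with a bounded loss of precision is related to \cite{FKP}. The local conditions are matched by a form of Harris's tensor product trick, as in \cite{BLGGT}. The rule above imitates the holonomy perturbations of gauge theory.

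\section{A cycle of extensions}\label{sec:cycle}

\subsection{A degeneration of the matrix algebra}\label{ss:order}

Let $\mathsf M,\mathsf U$ be finite free modules over $\cO$ (or over $L$). Let $D$ be free with basis $e_+,e_-$, and put $\mathsf N=\mathsf U\otimes D$. Define a subalgebra of $\End(\mathsf M\oplus\mathsf N)[z]$ by
\[
\fA=\fA(\mathsf M,\mathsf U)=
\begin{pmatrix}
\End(\mathsf M)[z]& z\Hom(\mathsf N,\mathsf M)[z]\\
z\Hom(\mathsf M,\mathsf N)[z]&(\End(\mathsf U)\otimes1)[z]+z^2\End(\mathsf N)[z]
\end{pmatrix}.
\]
It is free over $\cO[z]$ and contains all multiples of $z^2$. We write $\fA_R=\fA\otimes_{\cO[z]}R$. The fibre $\fA_0=\fA/z\fA$ is graded. Its pieces of degree $0,1,2$ are
\begin{equation}\label{eq:graded}
\End\mathsf M\times\End\mathsf U,\qquad
\Hom(\mathsf N,\mathsf M)\oplus\Hom(\mathsf M,\mathsf N),\qquad
\End\mathsf N/\End\mathsf U,
\end{equation}
and the last piece is spanned by products of elements of the second.

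\subsection{The cycle}

Let $U,M,V$ be as in Theorem~\ref{thmA}. We assume of the integer $j$ that
\begin{equation}\label{eq:j}
\begin{gathered}
\text{the Hodge--Tate weights of $V(j-1)$ are all at least $2$,}\\
\rH^1(F_v,V(j-1))=\rH^2(F_v,V(j))=0\quad\text{for all finite $v\in S$ prime to $p$.}
\end{gathered}
\end{equation}
Since $V^*(1)\simeq V$, the first condition gives $j\geq3$. It also gives $\rH^2(F_v,V(j))=0$ for $v\mid p$.

Let $G_F$ act on $e_+$ and $e_-$ by $\epsilon^{j-1}$ and $\epsilon^{-j}$. The product of the alternating forms on $U$ and $D$ is an invariant symmetric form on $U\otimes D$. Hence $X=M\oplus(U\otimes D)$ is orthogonal, and it is regular by \eqref{eq:j}. We have $\mathfrak{so}(X)=\mathfrak{so}(M)\oplus\mathfrak{sl}(U)\oplus\fu_1\oplus\fu_2$, where
\[
\fu_1=V(j-1)\oplus V(-j),\qquad \fu_2=\mathfrak{sl}(D)=L(2j-1)\oplus L\oplus L(1-2j).
\]
The image $\fu$ of $z\fu_1+z^2\fu_2$ in $\fA(M,U)_0$ is a nilpotent Lie subalgebra in which $\fu_2$ is central. Put $\fu^+=V(j-1)\oplus L(2j-1)$ and $\fu^-=V(-j)\oplus L(1-2j)$. These are subalgebras both of $\fu$ and of $\mathfrak{so}(X)$.

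\begin{prop}\label{prop:cycle}
Suppose that $\rH^2(G_S,V(j))\neq0$. Then there is a continuous cocycle $u:G_S\to\exp\fu$ with the following properties.
\begin{itemize}
\item[(i)] Its components $\beta_+\in\rH^1(G_S,V(j-1))$ and $\beta_-\in\rH^1(G_S,V(-j))$ are both non-zero.
\item[(ii)] At $v\mid p$ it is cohomologous to a cocycle with values in $\exp\fu^+$.
\item[(iii)] At the other finite $v\in S$ it is cohomologous to a homomorphism into $\exp L\subset\exp\fu_2$.
\end{itemize}
\end{prop}

\begin{proof}
By Poitou--Tate duality there is a non-zero class $\beta_-$ that is trivial at every $v\in S$. Represent it by a cocycle and fix local trivializations $x_v\in V(-j)$. Let $\beta_+$ range over a space of cocycles mapping isomorphically onto $\rH^1(G_S,V(j-1))$. By the Euler characteristic formula this space has dimension at least $md\geq3d$.

For a cochain $e=(e^+,e^0,e^-)$ with values in $\fu_2$, the map $\exp(\beta_++\beta_-+e)$ is a cocycle exactly when
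\[
\partial e=-\tfrac12[\beta_++\beta_-,\beta_++\beta_-].
\]
Twisting by $\exp x_v$ removes $\beta_-$ at $v$. It adds explicit local cochains to $e^-$ and to $e^0$, the latter linear in $\beta_+$. These cochains and the right-hand side of the equation define classes with compact support
\[
o^-\in\rH^2_c(G_S,L(1-2j)),\qquad o^0(\beta_+)\in\rH^2_c(G_S,L).
\]
They are the obstructions to solving for $e^-$ and $e^0$ in such a way that the twisted cochains are local coboundaries.

By the theorems of Soul\'e \cite{Sou} and Borel, $\rH^2(G_S,L(2j-1))=0$ and, because $F$ is totally real, $\rH^1(G_S,L(2j))=0$. The first vanishing lets us solve for $e^+$. The second group is dual to the one containing $o^-$, so $o^-=0$.

Finally, divide $\rH^2_c(G_S,L)$ by the images of the groups $\rH^1(F_v,L)$ with $v\in S$, $v\nmid p$. The quotient is dual to $\cO_F[1/p]^\times\otimes L$, so it has dimension at most $2d-1$. Hence $o^0(\beta_+)$ vanishes in this quotient for some $\beta_+\neq0$. The resulting cocycle satisfies (i) and (ii). It satisfies (iii) because $\rH^1(F_v,\fu^+)=0$ for $v\in S$, $v\nmid p$.
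\end{proof}

\section{An automorphy theorem for degenerations}\label{sec:aut}

\subsection{Statement}\label{ss:statement}

Assume that $F\supset\Q(\zeta_p)^+$. Put $K=F(\zeta_p)$, $K_\infty=F(\mu_{p^\infty})$ and $\Delta=\Gal(K_\infty/F)$, and fix a complex conjugation $c$. On $G_K$ the character $\epsilon$ takes values in $1+p\Z_p$, so $\epsilon^{1/2}$ is defined. We call a representation $r$ of $G_K$ \emph{polarized with multiplier $\epsilon^w$} if it carries a non-degenerate \emph{symmetric} form with
\[
\langle r(g)x,r(cgc)x'\rangle=\epsilon(g)^w\langle x,x'\rangle .
\]
Such an $r$ is totally odd in the sense of \cite[\S2.1]{BLGGT}. We call it \emph{unitary} if $w=0$.

Let $\mathsf M,\mathsf U$ be $\cO$-lattices with perfect symmetric forms, and give $D$ the perfect symmetric form in which $e_\pm$ are isotropic. Let $n$ be the rank of $\mathsf M\oplus\mathsf N$. Then $\fA=\fA(\mathsf M,\mathsf U)$ is stable under the adjoint $*$. Fix $s\in\frac12\Z$ with $s>1$. For $g\in G_K$, let $\delta(g)$ act trivially on $\mathsf M$ and by $\epsilon(g)^{\pm s}$ on $\mathsf U\otimes e_\pm$. Put
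\[
\cG(R)=\fA_R^\times\rtimes\Delta,
\]
where $\Gal(K_\infty/K)$ acts by conjugation by $\delta$, and $c$ acts by $x\mapsto(x^*)^{-1}$.

A \emph{representation} into $\cG(R)$ means a continuous homomorphism of the form $\rho(g)=(a(g),g|_{K_\infty})$. Its \emph{underlying} representation is $G_K\to\mathrm{GL}_n(R)$, $g\mapsto a(g)\delta(g)$. The trace of the underlying representation satisfies $\tr\rho(cgc)=\tr\rho(g^{-1})$.

Fix $0\neq z_1\in\varpi^2\cO$. Let $\mathbb D=\mathrm{Sp}\,L\langle y\rangle$ be the closed unit disc, on which we set $z=z_1y$.

\begin{thm}\label{thm:aut}
Let $\bar\rho:G_S\to\cG\bigl(\cO[z]/z(z-z_1)\bigr)$ be a representation. Let $\rho_0,\rho_1$ be its specializations at $z=0$ and $z=z_1$. Assume:
\begin{itemize}
\item[(a)] $\rho_1\epsilon^{(1-n)/2}$ belongs to a pure, regular, totally odd polarized compatible system over $K$.
\item[(b)] For $i=0,1$, the group $\rho_i(G_{K_\infty})$ spans the corresponding fibre of $\fA[1/p]$. The elements on which $\rho_1$ has $n$ distinct eigenvalues are dense in $G_{K_\infty}$.
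\item[(c)] For each finite $v\in S$ there are an open subgroup $H_v\subset G_K$ of a decomposition group at $v$, a smooth connected affinoid $\cZ_v$, and a continuous family $r_v:H_v\to\mathrm{GL}_n(\cO(\cZ_v))$, such that:
\begin{itemize}
\item $r_v$ equals $\rho_1$ at some point $\omega_v\in\cZ_v(L)$;
\item for some $\gamma_v:\mathbb D\to\cZ_v$, the pull-back $\gamma_v^*r_v$ underlies a representation into $\cG(L\langle y\rangle)$ that equals $\rho_0$ at $y=0$;
\item if $v\mid p$, the specializations of $r_v\epsilon^{(1-n)/2}$ are crystalline with constant Hodge--Tate weights.
\end{itemize}
\end{itemize}
Then there is a totally real extension $F'/F$ such that $\tr\rho_0|_{G_{F'K}}=\tr r_\pi$ for an automorphic representation $\pi$ of a definite unitary group for $F'K/F'$.
\end{thm}

Here $r_\pi$ is the semisimple Galois representation attached to $\pi$, twisted by $\epsilon^{(n-1)/2}$ so as to be conjugate self-dual. Up to semisimplification it is compatible with the local Langlands correspondence at split places. This includes the places above $p$, where $r_\pi\epsilon^{(1-n)/2}$ is de Rham with Hodge--Tate weights determined by $\pi_\infty$ (\cite[Thm.~2.3]{Gue}, \cite[Thm.~7.2.1]{EGH}).

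We shall use three further results.
\begin{itemize}
\item \emph{Patrikis--Taylor} \cite[Thm.~2.1]{PT}. A compatible system as in (a) with an irreducible member becomes cuspidal automorphic over a CM extension. This extension can be taken linearly disjoint from any given number field.
\item \emph{Newton--Thorne} \cite[Thm.~A]{NT}. Let $r$ be attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n$ over $K$, and suppose that $r(G_{K_\infty})$ is enormous. Then $\rH^1_f(F,\mathrm{ad}\,r)=0$. The image is enormous if its regular semisimple elements span the matrix algebra. Since the local components are generic, it follows that every conjugate self-dual first-order deformation of $r$ that is unramified almost everywhere and de Rham above $p$ is trivial (see \cite[\S1]{All}).
\item \emph{Liu} \cite[Thm.~1.0.2]{Liu}. Suppose that each reduction modulo $p^\ell$ of a lattice in a local $p$-adic representation is a subquotient of a lattice in a semistable representation, with Hodge--Tate weights in a fixed interval. Then the representation is semistable.
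\end{itemize}

\subsection{An approximate family}\label{ss:approx}

We first construct a base ring. Put $\cZ=\prod\cZ_v$ and $\gamma=(\gamma_v)$. Embed $\cZ$ as a closed subspace of a unit polydisc with coordinates $f_1,\dots,f_t$. Consider the space of triples $(\omega,y,w)\in\cZ\times\mathbb D\times\mathbb D^t$ with
\[
f_i(\omega)-f_i(\gamma(y))=y^3w_i\qquad(1\leq i\leq t).
\]
Its locus $y\neq0$ is open in $\cZ\times\mathbb D$, hence smooth. That locus contains $\cZ\times\{1\}$ and the graph of $\gamma$ over $\mathbb D-\{0\}$, which are connected and meet. So one reduced irreducible component $\mathcal Y$ contains both the point $x_0=(\gamma(0),0,0)$ and the point $x_1$ above $((\omega_v),1)$.

On $\mathcal Y$ we have $r_v\equiv\gamma_v^*r_v\pmod{z^3}$, and the multiples of $z^3$ lie in $z\fA$. Thus $r_v$ underlies a representation $\rho_v:H_v\to\cG(\cO(\mathcal Y))$ that specializes to $\rho_i$ at $x_i$. Write $a_v$ for its first component.

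Shrink $H_v$ so that the coordinates of $(a_v(g)-1)/p$ in a basis of $\fA$ are topologically nilpotent. The groups $H_v$ are topologically finitely generated. Let $R\subset\cO(\mathcal Y)$ be the closed $\cO$-algebra generated by $z/\varpi$ and by these coordinates, for $g$ in finite sets of generators. Then $R$ is a quotient of a power series ring over $\cO$, and is an $\cO$-flat domain. Each $\rho_v$ takes values in $\cG(R)$. For every $\ell$ we have $a_v\equiv1\pmod{p^\ell}$ on an open subgroup, because a finitely generated solvable group of finite exponent is finite. Put
\[
J=\ker\bigl((x_0,x_1):R\to\cO\times\cO\bigr).
\]
Since $R/J$ is torsion-free, $J\cap p^\ell R=p^\ell J$.

The compact $p$-adic Lie group $\bar\rho(G_S)$ is topologically finitely generated. Let $\Gamma\subset\cG(\cO[[z]])$ be the closed subgroup generated by lifts of its generators and by the elements $1+z(z-z_1)b$, with $b$ in a basis of $\fA$. Put $\Gamma^0=\ker(\Gamma\to\Delta)$. By (b) there is an integer $C\geq0$ such that
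\begin{equation}\label{eq:span}
\text{the $\cO[[z]]$-span of $\Gamma^0$ contains $p^C\fA$.}
\end{equation}
Let $\lambda$ be a topological generator of $\epsilon(G_K)$, and put $f(t)=\prod_{|i|\leq4}(t-\lambda^{si})$. As $s>1$, we have $f(\lambda^{-1})\neq0$. Set
\[
C'=4C+2\,\mathrm{ord}_pf(\lambda^{-1}),\qquad k=2C'+1.
\]
These constants are fixed before $F$ is enlarged.

Let $\Gamma'$ be the image of $\Gamma$ in $\cG(R/p^{2k}J)$. Since $z\in\varpi R$, it is an extension of $\bar\rho(G_S)$ by a finite $p$-group $\Pi$.

\begin{lemma}\label{lem:approx}
After replacing $F$ by a totally real extension, and $S$ by the places above it, we may assume the following.
\begin{itemize}
\item[(i)] $\bar\rho$ lifts to a surjection $\tilde\rho:G_S\to\Gamma'$.
\item[(ii)] For each finite $v\in S$, the restriction of $\tilde\rho$ to a decomposition group $G_v$ lifts to a representation $\rho_v:G_v\to\cG(R)$. This lift is obtained from one of the families above by restriction and conjugation.
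\item[(iii)] $K/F$ is unramified at all finite places and split at those in $S$, and $4\mid[F:\Q]$.
\item[(iv)] $\rho_1\epsilon^{(1-n)/2}$ is cuspidal automorphic.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an open normal subgroup of $\Gamma'$ that lies in the Frattini subgroup and meets $\Pi$ trivially, and let $G'$ be the quotient. A surjective lift of $G_F\to G'/\Pi$ to $G'$ gives a surjective lift of $\bar\rho$ to $\Gamma'$.

Let $\mathbb V$ be the locus where $G'$ acts freely in a faithful linear representation over $F$. Let $\mathbb Y$ be the twist of $\mathbb V/\Pi$ by $G_F\to G'/\Pi$. It is smooth and geometrically connected. Over any extension field, its points give lifts to $G'$, and every lift arises in this way by Hilbert's Theorem~90. It has points at the real places, since $|\Pi|$ is odd.

For each conjugacy class of $G'$, choose a separate finite place with an unramified local lift sending Frobenius into that class. The corresponding local points form a non-empty open set. Moret-Bailly's theorem \cite[Thm.~1.3]{MB} gives a totally real extension, split at these places, over which $\mathbb Y$ has a point lying in all these open sets. The resulting lift meets every conjugacy class, so it is surjective.

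Surjectivity persists over any further extension that is linearly disjoint from the field cut out by $G'$. Choose such a totally real extension with large enough completions at finitely many places \cite[Lem.~4.1.2]{CHT}. It removes the ramification outside $S$, which is finite, and it gives (iii). It also makes the first components of $\tilde\rho$ and of the conjugates of the $\rho_v$ trivial modulo $p^{2k}$ on decomposition groups. These components agree modulo $J$, hence modulo $p^{2k}J$, which gives (ii). A last extension, given by Patrikis--Taylor, yields (iv).
\end{proof}

Hypothesis (b) depends only on the image of $\bar\rho$, so it still holds.

\subsection{Correction at auxiliary primes}

Put $\mathsf J=J/p^kJ$ and $\mathfrak a=\fA_R\otimes_R\mathsf J$. For $\ell\geq k$, we identify $\mathfrak a$ with the kernel of $\cG(R/p^{\ell+k}J)\to\cG(R/p^\ell J)$. Through $\tilde\rho$, a finite quotient of $G_S$ acts on this profinite module. Its Pontryagin dual $\mathfrak n=\Hom_R(\fA_R,\mathsf J^\vee)$ is an $\fA_R$-bimodule, by the rule $(x\nu x')(w)=\nu(x'wx)$. Write $a$ for the first component of $\tilde\rho$.

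\begin{lemma}\label{lem:detect}
Let $\kappa\in\rH^1(G_S,\mathfrak n(1))$ satisfy $\kappa(\sigma)(a(\sigma))=0$ for all $\sigma\in G_{K_\infty}$. Then $p^{C'}\kappa=0$.
\end{lemma}

\begin{proof}
Write $x\mapsto\bar x$ for the map $R[G_{K_\infty}]\to\fA_R/p^k$. By \eqref{eq:span}, its image $\mathsf S$ contains all multiples of $p^C$. The formula $\partial(\sigma)=\kappa(\sigma)a(\sigma)$ defines a derivation $R[G_{K_\infty}]\to\mathfrak n$. The hypothesis says that $\partial(x)(1)=0$ for all $x$. Applied to a product, this gives
\[
\partial(x)(\bar x')+\partial(x')(\bar x)=0.
\]
Hence $\bar x=0$ implies $p^C\partial(x)=0$, and $\partial_1=p^C\partial$ is a derivation of $\mathsf S$. Then $x\mapsto p^C\partial_1(p^Cx)$ is a derivation of $\fA_R$ that extends $p^{3C}\partial$.

So the restriction of $p^{3C}\kappa$ to $G_{K_\infty}$ comes from the module of $R$-linear derivations $\fA_R\to\mathfrak n$ modulo inner ones. The group $\fA_R^\times$ acts trivially on that module, and also on the centralizer of $\fA_R$ in $\mathfrak n$. Choose $g\in G_K$ with $\epsilon(g)=\lambda$. It acts on both modules through $\delta(g)$. The algebra $\fA$ has a basis of eigenvectors for $\delta(g)$ with eigenvalues $\lambda^{si}$, $|i|\leq2$. Therefore $f(g)$ kills both modules.

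On the class of $\kappa$ in $\rH^1(G_{K_\infty},\mathfrak n)$, the element $g$ acts by $\lambda^{-1}$. Thus $f(\lambda^{-1})p^{3C}\kappa$ restricts to zero. The kernel of restriction embeds in $\mathfrak n^{G_{K_\infty}}/(g-\lambda^{-1})$. Since $p^C\mathfrak n^{G_{K_\infty}}$ centralizes $\fA_R$, this kernel is killed by $p^Cf(\lambda^{-1})$.
\end{proof}

The map $a$ modulo $p^k$, the action on $\mathfrak n(1)$, and all cocycles $G_S\to\mathfrak n(1)$ factor through one finite Galois group $\Gal(F^\sharp/F)$. By (b), we can choose $\sigma_1,\dots,\sigma_r\in G_{K_\infty}$ that represent the image of $G_{K_\infty}$ in this group, and such that each $\rho_1(\sigma_i)$ has distinct eigenvalues.

For each $N\geq2k$, choose distinct places $Q_N=\{q_1,\dots,q_r\}$ outside $S$ with Frobenius lifts $\phi_i$ that agree with $\sigma_i$ on $F^\sharp(\mu_{p^{2N}})$ and under $\rho_1$ modulo $p^N$. These places split in $K$, and their norms are $1$ modulo $p^{2N}$. Let $\tau_i$ lift a generator of tame inertia at $q_i$.

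\begin{prop}\label{prop:lift}
There is a representation $\rho_N:G_{S\cup Q_N}\to\cG(R/p^NJ)$, with first component $a_N$, such that:
\begin{itemize}
\item[(i)] $\rho_N\equiv\tilde\rho\pmod{p^kJ}$;
\item[(ii)] for finite $v\in S$, the restriction $\rho_N|_{G_v}$ is conjugate to $\rho_v$ under $1+p^kJ\fA_R$;
\item[(iii)] $a_N(\tau_i)=1+\eta_i\,a_N(\phi_i)$ for some $\eta_i\in p^kJ$.
\end{itemize}
\end{prop}

\begin{proof}
Call a representation modulo $p^\ell J$ with these three properties a solution of level $\ell$. Then $\tilde\rho$ is a solution of level $2k$, with $\eta_i=0$. Given a solution of level $\ell$, where $2k\leq\ell<N$, we construct one of level $\ell+1$.

Locally, the solution lifts to level $\ell+k$. At $v\in S$ this is clear. At $q_i$ we lift $a_N(\phi_i)$ and $\eta_i$ arbitrarily. The tame relation then holds, because $\delta(\phi_i)$ and the norm of $q_i$ are $1$ modulo $p^{2N}$.

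The admissible local lifts are stable under modification by cocycles with class in a subgroup $\mathcal L_v\subset\rH^1(F_v,\mathfrak a)$. For $v\in S$ we take $\mathcal L_v=0$. At $q_i$, since $\eta_i\mathfrak a=0$, we take
\[
\mathcal L_{q_i}=\{\xi:\xi(\tau_i)\in a(\sigma_i)\otimes\mathsf J\}.
\]
The annihilator of $\mathcal L_{q_i}$ consists of the unramified classes $\kappa$ with $\kappa(\phi_i)(a(\sigma_i))=0$. By Lemma~\ref{lem:detect}, the dual Selmer group is killed by $p^{C'}$. By Poitou--Tate duality, $p^{C'}$ therefore kills the locally trivial part of $\rH^2(G_{S\cup Q_N},\mathfrak a)$, and also the cokernel of
\[
\rH^1(G_{S\cup Q_N},\mathfrak a)\longrightarrow\bigoplus_{v\in S\cup Q_N}\rH^1(F_v,\mathfrak a)/\mathcal L_v .
\]

Lowering the level by $C'$ induces multiplication by $p^{C'}$ on $\mathfrak a$. So the reduction of our solution to level $\ell-C'$ lifts globally to level $\ell-C'+k$. Comparing this lift with the admissible local ones gives an element of the direct sum above. After lowering the level by $C'$ once more, this element comes from a global class. Modifying the lift by that class gives a solution of level $\ell-2C'+k=\ell+1$. Property (i) is preserved because $\ell-2C'\geq k$.
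\end{proof}

\subsection{Perturbed automorphic forms}

By Lemma~\ref{lem:approx}(iii), there is a unitary group in $n$ variables for $K/F$ that is compact at infinity and quasi-split at all finite places. By \cite[Thm.~5.4]{Lab}, we have $\rho_1=r_{\pi_1}$ for an automorphic representation $\pi_1$ of this group. Let $\cS_0$ be the $\cO$-module of algebraic modular forms of the weight of $\pi_1$, at a sufficiently small level that is hyperspecial outside $S$ and at which $\pi_1$ has fixed vectors.

Define $\cS_N$ by changing the level at each $q_i\in Q_N$ to the kernel of the map from the Iwahori subgroup onto the quotient $(\Z/p^N)^n$ of its torus. The representations $r_\pi$ give a continuous pseudocharacter $T_N$ of $G_K$, with values in the Hecke algebra of $\cS_N$ away from $S\cup Q_N$. Let $\mathfrak S$ be the product of $r$ copies of the symmetric group $S_n$.

\begin{lemma}\label{lem:hecke}
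The module $\cS_N/p^N$ has commuting automorphisms $x_{il},t_{il}$ $(1\leq i\leq r,\ 1\leq l\leq n)$, and an action of $\mathfrak S$ that permutes the second indices. All of these commute with $T_N$. Moreover:
\begin{itemize}
\item[(i)] $T_N(\phi_i^h\tau_i^{h'})=\sum_lx_{il}^ht_{il}^{h'}$ for all $h,h'\in\Z$.
\item[(ii)] The $t_{il}$ make $\cS_N/p^N$ a free module over $(\cO/p^N)[(\Z/p^N)^{rn}]$.
\item[(iii)] The module of coinvariants under the $t_{il}$ and $\mathfrak S$ is $\cS_0/p^N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q$ be the norm of $q_i$. The Hecke algebra at $q_i$ is presented by braid relations and by quadratic relations $T_w^2=q+c_wT_w$, for the simple reflections $w$ \cite{Vig}. Here $c_w$ is the sum of the $q-1$ values of a coroot on the residue field. Each term occurs $(q-1)/p^N$ times, so $c_w\equiv0\pmod{p^N}$. Thus modulo $p^N$ the Hecke algebra is the group algebra of $(\Z\times\Z/p^N)^n\rtimes S_n$, and the Bernstein elements reduce to the translations.

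Let $x_{il},t_{il}$ be the translations that correspond to $\phi_i,\tau_i$ under local reciprocity. The symmetric functions of the Bernstein elements are central, and their eigenvalues are read off from the cuspidal support. So (i) is local--global compatibility, as in \cite[\S2.2]{ACC}.

Since the level is sufficiently small, the forms of principal congruence level at $Q_N$ are a free module over the group ring of $\prod_i\mathrm{GL}_n(\cO_F/q_i)$. This gives (ii), and it identifies invariants with coinvariants for every subgroup. At Iwahori level, $(T_w+1)/(q+1)$ is the projector onto the invariants of the minimal parahoric attached to $w$. It is integral because $p$ is odd. These parahorics generate the maximal compact subgroup, and (iii) follows.
\end{proof}

Fix a non-principal ultrafilter on the integers $N$. Let $\mathbf G$ be the ultrapower of $G_K$. It contains $G_K$, and taking limits gives a map $\mathbf G\to G_K$, through which we view $\rho_0$ and $\rho_1$ as representations of $\mathbf G$. The elements chosen above define $\phi_i,\tau_i\in\mathbf G$, with $\rho_1(\phi_i)=\rho_1(\sigma_i)$.

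Since $R$ is compact, Proposition~\ref{prop:lift} gives in the limit a homomorphism $\rho_\infty:\mathbf G\to\mathrm{GL}_n(R)$ and elements $\eta_i\in J$. The function $\Theta=\tr\rho_\infty$ satisfies
\begin{equation}\label{eq:rule}
\Theta(\phi_i^h\tau_i)=\Theta(\phi_i^h)+\eta_i\,\Theta(\phi_i^{h+1})\qquad(h\geq0).
\end{equation}

Let $\cS_\infty$ be the completion of the ultraproduct of the modules $\cS_N/p^N$ at the maximal ideal of $\cO[[t_{il}-1]]$. By Lemma~\ref{lem:hecke}(ii), it is flat over this power series ring. For each finite quotient $\bar R$ of $R$, put
\[
\widetilde P(\bar R)=(\cS_\infty\otimes_\cO\bar R)\big/\bigl(t_{il}-1-\eta_ix_{il}\bigr)_{i,l},
\qquad
P=\varprojlim_{\bar R}\widetilde P(\bar R)_{\mathfrak S}.
\]
By Lemma~\ref{lem:hecke}(iii) and Nakayama's lemma, $P$ is a finitely generated $R$-module, and
\begin{equation}\label{eq:fibre}
P/JP=\cS_0\otimes_\cO R/J.
\end{equation}
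The $T_N$ give a pseudocharacter $T_\infty$ of $\mathbf G$, with commuting values in $\End_R(P)$. By Lemma~\ref{lem:hecke}(i), the function $\Theta=T_\infty$ also satisfies \eqref{eq:rule}.

Let $\mathfrak p=\ker x_1$, and let $\mathcal A$ be any non-zero Artinian quotient of $R_{\mathfrak p}$.

\begin{lemma}\label{lem:free}
The $\mathcal A$-module $P\otimes_R\mathcal A$ is free.
\end{lemma}

\begin{proof}
Modulo the maximal ideal of $\bar R$, the relations defining $\widetilde P(\bar R)$ become the regular sequence $(t_{il}-1)$. Their Koszul complex then shows that $\widetilde P(\bar R)$ is flat over $\bar R$.

Let $R'$ be the image of $R$ in $\mathcal A$. It is finite over $\cO$, and $R'[1/p]=\mathcal A$. Through the norm map, multiplication by $|\mathfrak S|$ on $P\otimes R'$ factors through the flat $R'$-module $\varprojlim_\ell\widetilde P(R'/p^\ell)$. Now invert $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:aut}}

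By \eqref{eq:fibre}, the eigensystem $\tr\rho_1$ cuts out a non-zero direct summand $P_1$ of $P\otimes\mathcal A$. Let $\mathcal C\subset\End(P_1)$ be the local $\mathcal A$-algebra generated by the values of $T_\infty$.

\begin{lemma}\label{lem:compare}
We have $T_\infty=\tr\rho_\infty$ in $\mathcal C$.
\end{lemma}

\begin{proof}
As $\rho_1$ is absolutely irreducible, the theorem of Nyssen and Rouquier gives a representation $\varrho:\mathbf G\to\mathrm{GL}_n(\mathcal C)$ that lifts $\rho_1$ and has trace $T_\infty$. Its image spans the matrix algebra. So its entries are $\mathcal C$-linear combinations of finitely many translates of $T_\infty$.

Call a bounded function on $\mathbf G$ \emph{admissible} if, modulo each $p^\ell$, it is a limit of continuous functions on the groups $\Gal(F_{S\cup Q_N}/K)$. The function $\rho_\infty$ is admissible by construction. So is $T_\infty$, because $P\otimes\bar R$ is the ultraproduct of the analogous quotients of the $\cS_N\otimes\bar R$, and these are finite of bounded order. Hence $\varrho$ is admissible.

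Next, we show that $\varrho$ and $\rho_\infty\otimes\mathcal C$ are de Rham at $v\mid p$, after the twist by $\epsilon^{(1-n)/2}$.

Let $\mathcal E$ be the $\cO$-span of $\varrho(\mathbf G)$. Fix $\ell$. The expression of $\varrho$ through translates of $T_\infty$ shows that, for almost all $N$, the $G_v$-module $\mathcal E/p^\ell$ is a quotient of the $\cO$-span of $G_K$ in $\prod_\pi\End(r_\pi)$. Here $\pi$ runs over the representations occurring in $\cS_N$. The weight and the level at $p$ are fixed. So the twisted $r_\pi$ are semistable over a fixed extension of $F_v$, with fixed Hodge--Tate weights. Liu's theorem applies to $\mathcal E$, and $\varrho$ is a quotient of a sum of copies of $\mathcal E[1/p]$.

For $\rho_\infty$, note that its restriction to $G_v$ is conjugate to $\rho_v$. Since $\mathcal Y$ is reduced and $R$ is compact, every finite quotient of $R$ factors through the image of $R$ at finitely many points of $\mathcal Y$. So Liu's theorem applies again, by (c).

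We now prove that $\varrho\simeq\rho_\infty$, by induction on the quotients of $\mathcal C$. Suppose that, over some quotient, the two are equal modulo an ideal $I\simeq L$. Write $\varrho=(1+\xi)\rho_\infty$. Then $\xi$ is an admissible cocycle with values in $\mathrm{ad}\,\rho_1$, and
\[
\tr(\xi(g)\rho_1(g))=T_\infty(g)-\tr\rho_\infty(g).
\]
This function is invariant under $g\mapsto cg^{-1}c$, so the first-order deformation defined by $\xi$ is conjugate self-dual. That deformation is a subquotient of $\varrho\oplus\rho_\infty$, so its twist is de Rham above $p$.

Subtract the two instances of \eqref{eq:rule}. Since $\eta_iI=0$, we find
\[
\tr\bigl(\rho_1(\sigma_i)^h\xi(\tau_i)\bigr)=0\qquad(h\geq0).
\]
For fixed $\ell$ and almost all $N$, the functions representing $\xi$ modulo $p^\ell$ are continuous cocycles. The tame relation therefore shows that $\xi(\tau_i)$ commutes with $\rho_1(\sigma_i)$. The latter has distinct eigenvalues, so $\xi(\tau_i)=0$. By conjugate self-duality, $\xi(c\tau_ic)=0$ as well.

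For almost all $N$, the representing cocycles are thus unramified outside $S$. There are only finitely many such cocycles modulo $p^\ell$, so $\xi$ comes from a continuous cocycle on $\Gal(F_S/K)$. By (b), the theorem of Newton--Thorne applies, and $\xi$ is a coboundary. This completes the induction.
\end{proof}

Let $P'$ be the largest quotient of $P$ on which $T_\infty=\tr\rho_\infty$. By Lemmas~\ref{lem:free} and~\ref{lem:compare}, the module $P'\otimes\mathcal A$ surjects onto the non-zero free $\mathcal A$-module $P_1$. So the annihilator of $P'$ maps to zero in every $\mathcal A$. Since $R$ is a Noetherian domain, this annihilator is zero.

As $P'$ is finitely generated, it follows that $P'\otimes_{R,x_0}L\neq0$. By \eqref{eq:fibre}, this is a quotient of $\cS_0[1/p]$ with eigensystem $\tr\rho_0$. This proves Theorem~\ref{thm:aut}.\qed

\section{Auxiliary representations}\label{sec:aux}

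To apply Theorem~\ref{thm:aut} we need an irreducible compatible system that resembles $X$ both locally and residually. We arrange each resemblance by a tensor product. The fields $K$ and $K_\infty$ are as in \S\ref{ss:statement}.

\subsection{Local models}

We say that two representations of a decomposition group at $v\nmid p$ are \emph{linked} if their monodromy operators have the same Jordan type. For $v\mid p$, we say that they are linked if, on all small enough open subgroups, they lie on the same connected component of the rigid space of crystalline lifts of the trivial representation. That space is smooth \cite[Thm.~3.3.8]{Kis}.

Being linked is an equivalence relation. It does not depend on bases, and it is compatible with sums, duals and tensor products. A potentially diagonalizable representation is linked to a sum of characters of an open subgroup. Two de Rham characters with the same labelled weights are linked (see \cite[\S1.4]{BLGGT}).

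\begin{lemma}\label{lem:tensor}
Suppose that a tensor product of strongly irreducible representations of $G_K$ is regular. Then it is absolutely irreducible on every open subgroup of $G_{K_\infty}$.
\end{lemma}

\begin{proof}
Let $H$ be the derived group of the identity component of the joint Zariski closure. It acts irreducibly on each factor, and it lies in the closure of every open subgroup of $G_{K_\infty}$. By regularity, the weights of $H$ on the product have multiplicity one. If a simple factor of $H$ acted non-trivially on two tensor factors, some weight would be repeated. So this does not happen, and the product is irreducible under $H$.
\end{proof}

\begin{prop}\label{prop:model}
Let $X$ be a regular unitary representation of $G_K$ of dimension $n_0\geq2$, unramified outside $S$. Suppose that the places above $p$ split in $K/F$, and that at each of them $X$ is linked to a sum of de Rham characters of the decomposition group. Then there are polarized representations $A,B$ of $G_K$ with the same multiplier, and a totally real cyclic extension $F_1/F$ disjoint from $K_\infty$, such that:
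\begin{itemize}
\item[(i)] $A$ is a tensor product of strongly irreducible representations, and $X\otimes A$ is regular.
\item[(ii)] $B$ is linked to $X\otimes A$ at every finite place, and it belongs to a pure, totally odd polarized compatible system.
\item[(iii)] Let $H\subset G_{K_\infty}$ be an open subgroup surjecting onto $\Gal(F_1/F)$. Then $B|_H$ is absolutely irreducible, and the elements with distinct eigenvalues on $B$ are dense in $H$.
\end{itemize}
All simple factors of the Zariski closure of the image of $B$ have rank one.
\end{prop}

\begin{proof}
We first recall a supply of Hilbert modular forms, over any totally real field. Let $\Sigma$ be a non-empty finite set of places prime to $p$, and let $w_0\notin\Sigma$ be another place prime to $p$. By \cite[Thm.~1.1]{Wei}, there is a newform of parallel weight $2$ that is an unramified twist of Steinberg at $\Sigma$ and above $p$, supercuspidal at $w_0$, and unramified elsewhere. It is ordinary, so it lies in a Hida family \cite{Wil}. In such a family the inertial types and monodromy operators away from $p$ are constant \cite[12.7.14]{Nek}.

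So in every large parallel weight congruent to $2$ modulo $p-1$ there is a non-CM form with the following properties. It is ordinary and potentially crystalline above $p$. Away from $p$, it has non-zero monodromy exactly at $\Sigma$, and it is projectively ramified exactly at $\Sigma\cup\{w_0\}$. Over a CM extension, a finite order twist of its Galois representation is polarized \cite[Lem.~A.2.5]{BLGGT}. We denote that twist by the same letter as the form.

Choose distinct places $v_2,\dots,v_{n_0}\notin S$ of $F$. Choose $F_1/F$ of degree $n_0$, split at $S$ and at the $v_e$, and totally ramified at some other place. For each finite $v\in S$ prime to $p$, partition the $n_0$ places of $F_1$ above $v$ according to the sizes of the Jordan blocks of the monodromy operator of $X$.

For $2\leq e\leq n_0$, choose two forms of the same weight $k_e$:
\begin{itemize}
\item a form $h_e$ over $F$, with $\Sigma=\{v_e\}$;
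\item a form $g_e$ over $F_1$, with $\Sigma$ consisting of the places above $v_e$ and the places lying in parts of size $e$.
\end{itemize}
Take the places $w_0$ above distinct new places of $F$ that split in $F_1$. Take $0\ll k_2\ll\dots\ll k_{n_0}$.

Finally, choose an algebraic character $\psi$ of $G_{KF_1}$ with $\psi\psi^c=1$, as follows \cite[Lem.~A.2.5]{BLGGT}. Pick one place of $K$ above each $v\mid p$. At the $n_0$ places of $KF_1$ above it, $\psi$ is to have the labelled weights of the $n_0$ characters to which $X$ is linked. Put
\[
A=\bigotimes_e\Sym^{e-1}h_e,\qquad
B=\mathrm{Ind}_{KF_1}^K\Bigl(\psi\otimes\bigotimes_e\Sym^{e-1}g_e\Bigr).
\]

The choice of weights gives (i). For (ii) at the places above $p$, note that $g_e$ and $h_e$ are linked to the same sum of two characters. At $v\in S$ prime to $p$, a Jordan block of size $e$ in $X$ gives $n_0!$ such blocks in $X\otimes A$. Each of the $e$ places in the corresponding part gives $n_0!/e$ such blocks in $B$, so the types agree. At $v_e$ both monodromy operators have all blocks of size $e$. At all other places both vanish.

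The ramification at the places $w_0$ shows that no two of the conjugates $g_e^\sigma$, for $\sigma\in\Gal(F_1/F)$, are twists of each other. By Goursat's lemma, the closure of every open subgroup of $G_{K_\infty}$ contains an independent copy of $\mathrm{SL}_2$ for each pair $(e,\sigma)$. Under the product of these copies, the $n_0$ summands of $B$ are irreducible and pairwise non-isomorphic. The group $H$ permutes them transitively, so $B|_H$ is irreducible.

Suppose that $g\in H$ permutes $t$ of the summands cyclically. Its eigenvalues there are the $t$-th roots of the eigenvalues of $g^t$ on one summand. On that summand $g^t$ is a scalar times $\bigotimes_e\Sym^{e-1}(b_e)$, with $b_e\in\mathrm{SL}_2$. By multiplying $g$ by elements of our copies of $\mathrm{SL}_2$, we can choose the $b_e$ arbitrarily, and independently for each cycle. A generic choice makes all the eigenvalues distinct. So every component of the Zariski closure of $H$ contains an element with distinct eigenvalues, which proves (iii).
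\end{proof}

\subsection{Absorbing the residual representation}

For a finite group, the tensor product of a representation with the regular representation depends only on its dimension. The next result lets us use this fact.

\begin{prop}\label{prop:absorb}
Let $\widetilde K/F$ be a finite Galois extension. After enlarging $\widetilde K$, there are a totally real extension $F'/F$ disjoint from $\widetilde K$, and a polarized representation $W$ of $G_{F'K}$ of dimension $m'=2[\widetilde K:F]>2$, such that:
\begin{itemize}
\item[(i)] $W$ belongs to a pure, totally odd polarized compatible system, and the gaps between its Hodge--Tate weights exceed any given bound.
\item[(ii)] Up to semisimplification, $\overline W$ is the restriction of two copies of the regular representation of $\Gal(\widetilde K/F)$.
\item[(iii)] The Zariski closure of the image of $W$ contains $\mathrm{SL}_{m'}$.
\end{itemize}
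\end{prop}

\begin{proof}
Enlarge $\widetilde K$ so that it contains $K$ and an $A_5$-extension of $F$ that is not totally real. Two copies of the regular representation over $\mathbb F_p$ carry a symplectic form with multiplier $\bar\epsilon^{\,1-m'}$. By \cite[Thm.~3.1.2]{BLGGT}, which has no irreducibility hypothesis, any such representation is the reduction of a cuspidal polarized one over a totally real extension disjoint from $\widetilde K$.

Make a solvable base change to a CM field $K_2$ that is unramified at all finite places over its maximal totally real subfield $F_2$ and split above $p$. Arrange also that $4\mid[F_2:\Q]$ and that $F_2$ has at least two places $v_1,v_2$ above $p$. We may take this base change disjoint from any given field. So we may assume that it preserves cuspidality and that $K_2$ is disjoint from $\widetilde K$. Descend to the definite unitary group.

The resulting eigensystem modulo $p$ occurs at every level that is pro-$p$ above $p$, since a non-zero smooth mod $p$ representation of a pro-$p$ group has invariants. Make the level sufficiently small away from $p$. Then the eigensystem lifts to characteristic zero in every weight, and with every smooth character of such a pro-$p$ group.

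At $v_1$ and $v_2$, use the character of the first congruence subgroup given by a matrix over the residue field. At $v_1$ take a matrix with irreducible characteristic polynomial. At $v_2$ take one whose characteristic polynomial has irreducible factors of degrees $m'-1$ and $1$. The local component is then supercuspidal at $v_1$, and has cuspidal support on $\mathrm{GL}_{m'-1}\times\mathrm{GL}_1$ at $v_2$ \cite{BK}. In particular its base change is cuspidal. We obtain an irreducible $W$ satisfying (i) and (ii), with any weights we choose.

Suppose that $W$ is not strongly irreducible. By regularity, it is induced from a proper extension $K_3/K_2$. Its Weil--Deligne representation at $v_2$ has irreducible constituents of dimensions $m'-1$ and $1$. This forces the inducing representation to be a character. The weights of an algebraic character factor through the maximal CM subfield, so regularity shows that $K_3$ is CM. Then $W$ is abelian over the Galois closure of $K_3$, which is CM and therefore disjoint from our $A_5$-extension. This contradicts (ii).

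So $W$ is strongly irreducible. There are finitely many conjugacy classes of proper connected irreducible subgroups of $\mathrm{SL}_{m'}$, and each has rank less than $m'-1$. Each of them would impose a linear relation, from a finite list, on the differences of the Hodge--Tate weights. Choosing weights that avoid these relations gives (iii). Finally, take $F'$ to be the maximal totally real subfield of $KK_2$.
\end{proof}

\begin{lemma}\label{lem:lattice}
After enlarging $L$, every unitary representation has a stable self-dual lattice with semisimple reduction. If two such reductions are isomorphic, then after enlarging $L$ there is an isometry of the lattices that is equivariant modulo $\varpi$.
\end{lemma}

\begin{proof}
After a ramified extension there is a stable lattice with semisimple reduction. Its dual lattice is also stable, with semisimple reduction. Choose an orthogonal basis of the first lattice, and rescale it to be orthonormal. In the new basis, the absolute value of a matrix entry is the geometric mean of its absolute values in the old basis and in the dual basis. So the new lattice is stable. For the same reason, the radical of the image of $\cO[G_K]$ kills its reduction.

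Two invariant symmetric forms on one residual representation differ by a self-adjoint automorphism of that representation. As $p$ is odd, this automorphism has a square root that is a polynomial in it, after extending the residue field. This gives a residual equivariant isometry. It lifts because the orthogonal group is smooth.
\end{proof}

\section{Proof of the main result}

Let $j$ satisfy \eqref{eq:j}, and suppose that $\rH^2(G_S,V(j))\neq0$. Let $X$ and $u$ be as in Proposition~\ref{prop:cycle}. From now on we enlarge $F$ and $S$ freely, and we write $S_0$ for the places above the original set $S$. The classes $\beta_\pm$ remain non-zero. They remain non-zero even on $G_{K_\infty}$, because $V^{G_{K_\infty}}=\Hom_{G_{K_\infty}}(M,U)=0$ by Lemma~\ref{lem:tensor}.

\subsection{The two ends of the family}

If $(\ ,\ )$ is the orthogonal form on $X$, then $\langle x,x'\rangle=(x,cx')$ makes $X|_{G_K}$ unitary. With $s=j-\frac12$, we have
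\[
X|_{G_K}=M\oplus\bigl(U\epsilon^{-1/2}\otimes(\epsilon^s\oplus\epsilon^{-s})\bigr),
\]
and the form has the shape required in \S\ref{ss:statement}.

Enlarge $F$ so that Proposition~\ref{prop:model} applies to $X$, and let $A,B,F_1$ be as given there. Apply Proposition~\ref{prop:absorb} to a field $\widetilde K$ that splits the reductions of $X\otimes A$ and $B$, and that contains $F_1$ and the first layer of $K_\infty/K$. Replace $F$ by $F'$. Then $G_{K_\infty}$ still surjects onto the Galois group of $F_1$.

Take the gaps of $W$ so large that $X\otimes A\otimes W$ is regular, and let $n$ be its dimension. Twist $W$ by an algebraic character so that $B\otimes W$ has multiplier $\epsilon^{1-n}$. Define unitary representations
\[
Y=A\otimes W\otimes\epsilon^{(n-1)/2},\qquad
\rho^{\rm ss}=X\otimes Y,\qquad
\rho_1=B\otimes W\otimes\epsilon^{(n-1)/2}.
\]
By Proposition~\ref{prop:absorb}(ii), the reductions of $\rho^{\rm ss}$ and $\rho_1$ have the same semisimplification.

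Use Lemma~\ref{lem:lattice} to choose lattices $\mathsf M\subset M\otimes Y$ and $\mathsf U\subset U\epsilon^{-1/2}\otimes Y$, and to realize $\rho_1$ on $\mathsf M\oplus\mathsf N$ with $\rho_1\equiv\rho^{\rm ss}\pmod\varpi$. After a ramified extension of $L$, the congruence holds modulo $\varpi^6$. Put $z_1=\varpi^2$ and $\fA=\fA(\mathsf M,\mathsf U)$.

Extend $\rho^{\rm ss}$ and $\rho_1$ to $G_F$ by $c\mapsto(1,c)$. Then $\rho^{\rm ss}$ takes values in $\cG(\cO[z])$. Since the multiples of $z^2$ lie in $\fA$, the representation $\rho_1$ takes values in the fibre of $\cG$ at $z=z_1$, and it is congruent there to $\rho^{\rm ss}$ modulo $z_1$.

Rescale $u$ by the automorphism of $\fu$ that multiplies $\fu_i$ by $p^{i\ell}$, with $\ell$ large, so that $u\otimes1$ takes values in $1+z_1\fA_0$. Put
\[
\rho_0=(u\otimes1)\cdot\rho^{\rm ss}.
\]
On orthogonal elements, $x\mapsto(x^*)^{-1}$ is conjugation by $X(c)$. So $\rho_0$ is a representation of $G_F$ into the fibre of $\cG$ at $z=0$. The representations $\rho_0$ and $\rho_1$ agree modulo $z_1$, so they glue to a representation $\bar\rho$ over $\cO[z]/z(z-z_1)$.

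\begin{prop}\label{prop:hyp}
The representation $\bar\rho$ satisfies the hypotheses of Theorem~\ref{thm:aut}.
\end{prop}

\begin{proof}
Hypothesis (a) holds by construction.

\emph{Hypothesis (b) for $\rho_1$.} The factor $\mathrm{SL}_{m'}$ acting on $W$ is independent of the rank one factors acting on $B$. So (b) for $\rho_1$ follows from Proposition~\ref{prop:model}(iii).

\emph{Hypothesis (b) for $\rho_0$.} Let $\mathcal B\subset\fA_0[1/p]$ be the span of $\rho_0(G_{K_\infty})$. It is a subalgebra normalized by $\rho_0(G_K)$. Let $\mathfrak r$ be the radical of $\fA_0[1/p]$ and $\mathfrak m$ the semisimple quotient. It is enough to show that $\mathcal B$ surjects modulo $\mathfrak r^2$.

By Lemma~\ref{lem:tensor}, the representations $M\otimes Y$ and $U\otimes Y$ of $G_{K_\infty}$ are absolutely irreducible, and their dimensions differ. So $\mathcal B$ surjects onto $\mathfrak m$. By \eqref{eq:graded}, $\mathfrak r/\mathfrak r^2$ is a sum of four simple bimodules, which are pairwise non-isomorphic once the action of $\delta$ is included. Hence the image of $\mathcal B\cap\mathfrak r$ is the sum of some of them.

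Suppose that one of them, $\mathfrak s$, is missing. The image of $\mathcal B$ in $\mathfrak m\oplus\mathfrak s$ is then the graph of a derivation, and this derivation is inner. So the $\mathfrak s$-component of $u\otimes1$ is a coboundary on $G_{K_\infty}$. Up to sign this component is $\beta_+\otimes1$ or $\beta_-\otimes1$, which is a contradiction.

\emph{Hypothesis (c) at $v\mid p$.} Write $uX=x^{-1}(u^+X)x$, where $u^+=\exp(b_1+b_2)$ is a cocycle with $b_i\in\fu^+\cap\fu_i$. We may take $x\in\exp(\fu^+)\exp(\fu^-)$, because the remaining factor $\exp L$ is central and invariant. The algebras $\fu^\pm$ are graded subalgebras of $\mathfrak{so}(X)$ consisting of nilpotent elements. So $x$ lifts to a unit $\tilde x$ of $\fA(M,U)$, and $\tilde u=\exp(zb_1+z^2b_2)$ is a cocycle. Therefore
\begin{equation}\label{eq:disc}
\tilde x^{-1}(\tilde uX)\tilde x\otimes Y
\end{equation}
is a representation into $\cG(L\langle y\rangle)$ that equals $\rho_0$ at $y=0$.

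Each specialization of $\tilde uX$ is a successive extension with graded pieces $U(j-1)$, $M$, $U(-j)$, starting from the subrepresentation. A crystalline representation whose Hodge--Tate weights are all at least $2$ satisfies $\rH^1=\rH^1_f$. So by \eqref{eq:j} these specializations are crystalline on any open subgroup on which $X$ is.

On a small open subgroup, the twist of \eqref{eq:disc} thus gives a map from $\mathbb D$ to the space of crystalline lifts. At $y=0$ the underlying representation is $\rho^{\rm ss}$. So the image lies in the component of $\rho^{\rm ss}$, which contains $\rho_1$ by Proposition~\ref{prop:model}(ii). Take $\cZ_v$ to be a connected affinoid open subset that contains this image and $\rho_1$.

\emph{Hypothesis (c) at $v\nmid p$.} If $v\in S_0$, use \eqref{eq:disc} with $\tilde u=\exp(z^2b)$ on a small open subgroup, where $\exp b$ is the homomorphism of Proposition~\ref{prop:cycle}(iii). If $v\notin S_0$, then $uX$ is unramified. In that case, lift the image of a high power of Frobenius to an element close to $1$, and tensor with $Y$.

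In both cases we get a family over $\mathbb D$ whose monodromy operator has the Jordan type of that of $\rho_1$ at every point. Let $q$ be the norm of $v$. On a small open subgroup, such a family is the exponential of a pair of matrices $(\Psi,\mathcal N)$ with $[\Psi,\mathcal N]=\log_p(q)\,\mathcal N$. The pairs with $\mathcal N$ in a fixed nilpotent orbit form an affine bundle over that orbit, which is smooth and connected. Take $\cZ_v$ to be a connected affinoid open subset that contains the image of $\mathbb D$ and the point $\rho_1$. On $\cZ_v$ the pair is bounded, so it exponentiates to a representation of a small open subgroup.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

By Proposition~\ref{prop:hyp} and Theorem~\ref{thm:aut}, after a further extension of $F$ there is an automorphic representation $\pi$ of a definite unitary group with
\[
r_\pi\simeq\bigl(U(j-1)\otimes Y\bigr)\oplus\bigl(M\otimes Y\bigr)\oplus\bigl(U(-j)\otimes Y\bigr).
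\]
The three summands are irreducible by Lemma~\ref{lem:tensor}. By \cite[Cor.~5.3]{Lab}, the base change of $\pi$ to $\mathrm{GL}_n$ is an isobaric sum of unitary discrete representations. By the classification of M{\oe}glin--Waldspurger, a non-cuspidal summand would give two constituents of $r_\pi$ that differ by a twist by $\epsilon$ (see the proof of \cite[Thm.~2.3]{Gue}). Comparing dimensions and determinants shows that there are no such constituents.

So all the summands are cuspidal. By the Jacquet--Shalika bound, at an unramified place of norm $q$ the ratio of two Frobenius eigenvalues then has absolute value less than $q$. But the first and third summands have eigenvalues with ratio $q^{2j-1}$. This contradiction proves (i).

For (ii), put $\mathbb H^2=\varprojlim_n\rH^2(F_S/F(\mu_{p^n}),T)$. Since $G_S$ has $p$-cohomological dimension at most $2$, the module of coinvariants of $\mathbb H^2(j)$ is $\rH^2(G_S,T(j))$. By (i), this is finite for all large $j$, and such $j$ meet every class modulo $p-1$. So $\mathbb H^2$ is torsion on every component of the Iwasawa algebra. This is equivalent to the weak Leopoldt conjecture for $V$ \cite[\S1.3]{PR}.\qed

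\subsection{Proof of Corollary~\ref{corB}}

The conjecture is unaffected by Tate twists, and it passes to direct sums and direct summands. The Galois representation of a non-CM newform or elliptic curve is strongly irreducible, and so are its symmetric powers.

For (i), order the forms so that $g$ and $h$ have different weights. Then $V_g\otimes V_h$ is regular, so it is strongly irreducible by Lemma~\ref{lem:tensor}. Let $M$ be its orthogonal Tate twist, and let $U$ be the Tate twist of $V_f$ with determinant $\epsilon$. Theorem~\ref{thmA} applies.

For (ii), write $V_i=V_pE_i$. Theorem~\ref{thmA} applies to $V_i\otimes(\Sym^{2b}V_{i'})(-b)$ for all $b\geq1$ and $i,i'\in\{1,2\}$. Taking $i=i'$ and passing to summands gives the conjecture for every odd symmetric power of $V_i$. By the K\"unneth formula, the odd-degree cohomology of $E_1\times E_2^n$ is a sum of Tate twists of $V_1\otimes\Sym^{2b}V_2$ and $\Sym^{2b+1}V_2$, with $b\geq0$. All of these have now been treated.\qed

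\begin{thebibliography}{BLGGT}
\bibitem[ACC+]{ACC} P.~Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[All]{All} P.~Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[BC]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem[BK]{BK} C.~Bushnell and P.~Kutzko, \emph{Semisimple types in $\mathrm{GL}_n$}, Compositio Math. 119 (1999).
\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[Cas]{Cas} F.~Castella, \emph{A formula of Perrin-Riou and characteristic power series of signed Selmer groups}, arXiv preprint (2025).
\bibitem[CHT]{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
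\bibitem[EGH]{EGH} M.~Emerton, T.~Gee and F.~Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).
\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare and S.~Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).
\bibitem[GK]{GK} T.~Gee and M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).
\bibitem[Gue]{Gue} L.~Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compositio Math. 147 (2011).
\bibitem[Jan]{Jan} U.~Jannsen, \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}, in Galois groups over $\Q$, MSRI Publ. 16 (1989).
\bibitem[Kat]{Kat} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
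\bibitem[Kis]{Kis} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[KLZ]{KLZ} G.~Kings, D.~Loeffler and S.~Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).
\bibitem[Lab]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press (2011).
\bibitem[Liu]{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem[MB]{MB} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'ENS 22 (1989).
\bibitem[Nek]{Nek} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[NT]{NT} J.~Newton and J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
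\bibitem[Pan]{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques des repr\'esentations $p$-adiques}, Ast\'erisque 229 (1995).
\bibitem[PT]{PT} S.~Patrikis and R.~Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compositio Math. 151 (2015).
\bibitem[Sou]{Sou} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. 55 (1979).
\bibitem[SW]{SW} C.~Skinner and A.~Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[Tho]{Tho} J.~Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\mathrm{GL}(2)$}, arXiv:2608.07186.
\bibitem[Vig]{Vig} M.-F.~Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\overline{\mathbb F}_p$-representations}, Math. Ann. 331 (2005).
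\bibitem[Wei]{Wei} J.~Weinstein, \emph{Hilbert modular forms with prescribed ramification}, Int. Math. Res. Not. (2009).
\bibitem[Wil]{Wil} A.~Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. 94 (1988).
\end{thebibliography}

\end{document}
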